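\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{\textbf{Remarks}}

\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Two-Term Weyl Asymptotics for the Stokes Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Stokes eigenvalues, Weyl's law, harmonic pressure, buckling problem}

\begin{abstract}
The leading term in Weyl's law for the Stokes operator with the no-slip condition has been known since the work of M\'etivier and Babenko. We prove this law with the optimal remainder for every bounded smooth domain $\Omega\subset\R^n$, $n\ge2$. If the periodic billiard trajectories have measure zero, we also obtain the second term. For $n=3$ the number of eigenvalues below $\lambda$ is then
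\[
\frac{|\Omega|}{3\pi^2}\lambda^{3/2}-\frac{3|\partial\Omega|}{16\pi}\lambda+o(\lambda).
\]
Under the same hypothesis we establish the two-term formula for the buckling problem conjectured by Buoso, Luzzini, Provenzano and Stubbe. The integrated formulas hold without any hypothesis on the billiard. As in the resolvent method of Abe, Giga and Hieber, the harmonic pressure is treated as a boundary quantity, and a scalar theorem is carried over to the Stokes system by localization.
\end{abstract}

\maketitle

\section{Introduction and main results}

The eigenvalues of the Stokes operator are the decay rates of slow viscous flows in a container. Their growth governs Galerkin approximations of the Navier--Stokes equations and bounds for the dimension of attractors. Throughout, $\Omega\subset\R^n$, $n\ge2$, is a bounded domain with $C^\infty$-boundary $\Gamma$ and outward unit normal $n_\Omega$. We denote by $N_S(\lambda)$ the number of eigenvalues below $\lambda$, counted with multiplicity, of the problem
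\[
-\Delta v+\nabla q=\lambda v,\quad \dv v=0\quad\text{in }\Omega,\qquad v=0\quad\text{on }\Gamma. \tag{1.1}
\]
Let $a_n$ be $(2\pi)^{-n}$ times the volume of the unit ball of $\R^n$. M\'etivier \cite{Me} and Babenko \cite{Ba} showed that $N_S(\lambda)\sim(n-1)a_n|\Omega|\lambda^{n/2}$; see \cite{Ko}, \cite{Le} for remainder estimates and \cite{Il} for bounds of Li--Yau type.

Much more is known about the counting function $N_D$ of the Dirichlet Laplacian. Seeley \cite{Se} and Pham The Lai \cite{Ph} proved that
\[
N_D(\lambda)=a_n|\Omega|\lambda^{n/2}+O(\lambda^{(n-1)/2}). \tag{1.2}
\]
Let us call $\Omega$ \textit{non-periodic} if the periodic points of its billiard form a set of measure zero. Convex domains with analytic boundary \cite{SV} and generic domains \cite{PS} are non-periodic. For non-periodic domains, Ivrii \cite{Iv} proved Weyl's conjecture
\[
N_D(\lambda)=a_n|\Omega|\lambda^{n/2}-\tfrac14a_{n-1}|\Gamma|\lambda^{(n-1)/2}+o(\lambda^{(n-1)/2}). \tag{1.3}
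\]
The formula obtained by integrating (1.3) over $(0,\lambda)$ is valid for every smooth domain \cite{FG}. Two-term formulas are also available for plates and for linear elasticity \cite{SV}, \cite{CFLV}. Their proofs use wave propagation for local elliptic boundary problems, and the pressure in (1.1) is non-local. To our knowledge, the analogues of (1.2) and (1.3) for the Stokes operator have remained open.

We prove both of them here. The argument also covers the buckling problem
\[
\Delta^2f=-\lambda\Delta f\quad\text{in }\Omega,\qquad f=\partial_nf=0\quad\text{on }\Gamma, \tag{1.4}
\]
whose counting function we denote by $N_B$. Its eigenvalues are the non-zero eigenvalues of the Krein Laplacian. Weyl's law with larger remainders is found in \cite{Gr}, \cite{AGMT}. A second term for $N_B$ was conjectured in \cite{BLPS} and verified there for balls and intervals.

The pressure is also treated as a boundary quantity in the work of Abe, Giga and Hieber \cite{AGH} on $L^\infty$-resolvent estimates; see \cite{AG} for its origin and \cite{GS}, \cite{Sh} for extensions to non-smooth domains. They use that the pressure solves the Neumann problem
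\[
\Delta q=0\ \text{ in }\Omega,\qquad \partial_nq=\dv_\Gamma W(v)\ \text{ on }\Gamma,\qquad W(v)=-(\nabla v-\nabla^Tv)n_\Omega. \tag{1.5}
\]
The pressure is therefore controlled by the vorticity on the wall. This lets them carry a scalar elliptic argument over to the Stokes system, after localizing to a scale that is large compared with $|\lambda|^{-1/2}$. Their parameter stays in a sector away from the spectrum. We work on the spectral half-line. While they use a sup-norm estimate for (1.5), we use an $L^2$-estimate of a related boundary expression on spectral clusters.

To state the results, we set
\[
\kappa_n=\frac4\pi\int_0^{\pi/2}\cos^{n-1}\varphi\,d\varphi,\qquad\text{so that}\quad\kappa_2=\frac4\pi,\quad\kappa_3=1.
\]

\begin{thm}
Let $\Omega$ be a bounded smooth domain in $\R^n$, $n\ge2$. Then, as $\lambda\to\infty$,
\begin{align*}
N_S(\lambda)&=(n-1)a_n|\Omega|\lambda^{n/2}+O(\lambda^{(n-1)/2}),\\
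N_B(\lambda)&=a_n|\Omega|\lambda^{n/2}+O(\lambda^{(n-1)/2}).
\end{align*}
\end{thm}

The main result identifies the second term under Ivrii's hypothesis.

\begin{thm}
Assume in addition that $\Omega$ is non-periodic. Then
\begin{align*}
N_S(\lambda)&=(n-1)a_n|\Omega|\lambda^{\frac n2}-\frac{n-1+\kappa_n}{4}\,a_{n-1}|\Gamma|\lambda^{\frac{n-1}2}+o(\lambda^{\frac{n-1}2}), \tag{1.6}\\
N_B(\lambda)&=a_n|\Omega|\lambda^{\frac n2}-\frac{1+\kappa_n}{4}\,a_{n-1}|\Gamma|\lambda^{\frac{n-1}2}+o(\lambda^{\frac{n-1}2}). \tag{1.7}
\end{align*}
\end{thm}

After one integration, the hypothesis on the billiard can be dropped.

\begin{thm}
For every bounded smooth domain,
\[
\int_0^\lambda N_S(s)\,ds=\frac{2(n-1)}{n+2}a_n|\Omega|\lambda^{\frac{n+2}2}-\frac{n-1+\kappa_n}{2(n+1)}a_{n-1}|\Gamma|\lambda^{\frac{n+1}2}+o(\lambda^{\frac{n+1}2}).
\]
The integrated form of (1.7) holds as well.
\end{thm}

\begin{rems}
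(i) By Theorem 1.3, there is no smooth domain for which the remainders in Theorem 1.1 can be improved. Taking the Laplace transform, we find for the Stokes eigenvalues $\lambda^S_j$ that
\[
\sum_je^{-t\lambda_j^S}=\frac{(n-1)|\Omega|}{(4\pi t)^{n/2}}-\frac{(n-1+\kappa_n)|\Gamma|}{4(4\pi t)^{(n-1)/2}}+o(t^{-(n-1)/2}),\qquad t\downarrow0.
\]
This trace was also studied in \cite{Li}. We stress that its boundary coefficient is not $n-1$ times the Dirichlet one. The term $\kappa_n$ is produced by the pressure.

(ii) The constant can be checked on the unit ball of $\R^3$. The Stokes eigenvalues are the squared positive zeros of the Bessel functions $J_{l+1/2}$ and $J_{l+3/2}$, $l\ge1$, with multiplicity $2l+1$. If $z_l$ counts the zeros of $J_{l+1/2}$ in $(0,\sqrt\lambda)$, then $N_S-2N_D=-2\sum_lz_l+O(\sqrt\lambda)\sim-\lambda/4$. This agrees with (1.3) and (1.6). The coefficient in (1.6) is also the formal incompressible limit of the coefficient for clamped elastic bodies \cite{SV}, \cite{CFLV}. Those results concern fixed Lam\'e constants and do not give (1.6).

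(iii) For non-periodic domains, (1.6) implies the P\'olya-type bound $N_S(\lambda)\le(n-1)a_n|\Omega|\lambda^{n/2}$ for all large $\lambda$. Likewise, (1.7) shows that the inequality $\lambda_j^B\ge\lambda^D_{j+1}$ between buckling and Dirichlet eigenvalues, conjectured by Payne \cite{Pa}, has at most finitely many exceptions in such a domain.
\end{rems}

The proof has three steps. We write $k=\sqrt\lambda$ and $h=1/k$.

\medskip
\noindent(i) (Reduction to the pressure) We prove the exact identities
\[
N_S=(n-1)N_D+\nu_1-\nu_2,\qquad N_B=N_D-\nu_1. \tag{1.8}
\]
Here $\nu_j(\lambda)$ is the number of negative eigenvalues of a self-adjoint operator $T_j(\lambda)$ acting on boundary values of harmonic functions.

\medskip
\noindent(ii) (Error estimates) The operators $T_j$ have poles at the Dirichlet eigenvalues. We show that replacing $\lambda$ by $z=\lambda+i\varepsilon k$ changes $T_j$ by an operator of small relative rank plus one of small norm. We also show that $T_j(z)$ is close to the constant $2^{-j}$ at boundary frequencies much larger than $k$. This gives Theorem 1.1.

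\medskip
\noindent(iii) (Localization) We test $T_j(z)$ on wave packets of width $h^{1/2}$. It multiplies a packet by an explicit symbol and adds packets located further along the billiard trajectory. If the trajectory does not close up, these do not contribute to the trace of the resolvent of $T_j(z)$. The eigenvalues of $T_j(\lambda)$ are therefore distributed according to a mixture of Cauchy laws, from which we read off $\nu_j$. Glancing rays need no analysis in this step, because they form a null set and the resolvent is bounded.

\medskip
Several tools are borrowed. Counting eigenvalues by the index of a boundary operator goes back to Friedlander \cite{F1}, who treated the buckling problem in \cite{F2}. The splitting of pressures in Section 2 is related to that of Crouzeix \cite{Cr} for $\lambda=0$. Rellich estimates for spectral clusters appear in \cite{BH}, and the beams in Section 4 are a form of Gaussian beams \cite{Ra}. The combination of Stieltjes transforms with low-rank perturbations is familiar from random matrix theory. For the Dirichlet-to-Neumann map itself, the distribution of eigenvalues was found by Hassell and Ivrii \cite{HI} by a different method.

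Sections 2, 3 and 4 carry out the steps (i), (ii) and (iii). Two elementary estimates for the Helmholtz equation are proved in Appendix A.

\section{Reduction to the harmonic pressure}

We first establish (1.8) and then express $\nu_1$ and $\nu_2$ through operators on $\Gamma$. All function spaces are complex, and the subscripts $\Omega$ and $\Gamma$ indicate $L^2$-norms and inner products. We write $D$ for $-\Delta$ with the Dirichlet condition, acting componentwise on vector fields. We call $\lambda\ge1$ \textit{regular} if it is not an eigenvalue of $D$, of (1.1) or of (1.4). Since counting functions are monotone, it suffices to consider regular $\lambda$.

\subsection{A counting identity}

For a Hermitian form $a$ on a space $Z$, let $\ind(a;Z)$ be the maximal dimension of a subspace on which $a$ is negative definite. The index is additive over $a$-orthogonal direct sums. Let $\mathcal H$ be the space of harmonic functions in $L^2(\Omega)$. We define $\nu_1(\lambda)$ and $\nu_2(\lambda)$ as the indices on $\mathcal H$ of the forms
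\[
\big(D(D-\lambda)^{-1}q,q\big)_\Omega\qquad\text{and}\qquad\big\langle(D-\lambda)^{-1}\nabla q,\nabla q\big\rangle, \tag{2.1}
\]
respectively. The bracket is the pairing of $H^1_0$ with $H^{-1}$.

\begin{prop}
The identities (1.8) hold for all regular $\lambda$.
\end{prop}

\begin{proof}
Consider $b(f,\psi)=((D-\lambda)f,D\psi)_\Omega$ on $H^2\cap H^1_0$. Its index is $N_D(\lambda)$, and its index on $H^2_0$ is $N_B(\lambda)$. On $H^2_0$ it is a compact perturbation of a coercive form, and it has trivial kernel since $\lambda$ is regular. By the Fredholm alternative, $H^2\cap H^1_0$ is the direct sum of $H_0^2$ and its $b$-orthogonal complement. The complement consists of the functions $f=(D-\lambda)^{-1}q$ with $q\in\mathcal H$. For these, $b(f,f)$ is the first form in (2.1). Hence $N_D=N_B+\nu_1$.

Next consider $a(v,w)=(\nabla v,\nabla w)_\Omega-\lambda(v,w)_\Omega$ on $H^1_0(\Omega)^n$, which has index $nN_D(\lambda)$. The closed subspaces
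\[
V=\{v\in H^1_0(\Omega)^n\mid\dv v=0\}\qquad\text{and}\qquad\nabla H^2_0(\Omega)
\]
are $a$-orthogonal, and $a(\nabla f,\nabla f)=b(f,f)$ for $f\in H^2_0$. The indices of $a$ on them are thus $N_S(\lambda)$ and $N_B(\lambda)$. As before, $a$ is invertible on each of them. So $H^1_0(\Omega)^n=V\oplus\nabla H^2_0\oplus Z$, where $Z$ is the $a$-orthogonal complement of the first two summands.

By de Rham's theorem, $v$ is $a$-orthogonal to $V$ if and only if $(D-\lambda)v=\nabla q$ for some $q\in L^2(\Omega)$. It is then $a$-orthogonal to $\nabla H^2_0$ if and only if $q$ is harmonic. In that case $a(v,v)$ is the second form in (2.1). Hence $nN_D=N_S+N_B+\nu_2$, and (1.8) follows.
\end{proof}

\subsection{Operators on the boundary}

Let $S=(-\Delta_\Gamma)^{1/2}$, and let $\Pi_R$ be the spectral projection of $S$ for $[0,R]$. We norm $H^s=H^s(\Gamma)$ by $\|(1+S^2)^{s/2}g\|_\Gamma$. For $z$ outside the spectrum of $D$, let $E_zg$ be the solution of $(\Delta+z)w=0$ with $w=g$ on $\Gamma$. We put
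\[
\Lambda_zg=\partial_nE_zg,\qquad E=E_0,\qquad X_lg=(\partial_lEg)|_\Gamma .
\]
Thus $X=\nabla_\Gamma+n_\Omega\Lambda_0$ and $\partial_lE=EX_l$.

We use the following classical facts. The map $E:H^{-1/2}\to\mathcal H$ is an isomorphism \cite{LM}. The operators $\Lambda_0$, $E^*E$ and $E^*D^{-1}E$ are classical pseudodifferential operators on $\Gamma$ \cite{Bo}. Their principal symbols are those of the half space, namely $|\xi|$, $1/(2|\xi|)$ and $1/(8|\xi|^3)$. In particular, $X$ has the principal symbol $i\xi+|\xi|n_\Omega$, of squared length $2|\xi|^2$.

We define bounded operators from $H^{-1/2}$ to $L^2(\Omega)$ and $L^2(\Omega)^n$ by
\[
G_1=E,\qquad G_2=D^{-1/2}\nabla E .
\]
With $c_j=2^{-j}$, the facts above show that
\[
G_j^*G_j-c_j(1+S^2)^{-1/2}\quad\text{is pseudodifferential of order }-2. \tag{2.2}
\]
Green's formula gives $E^*=-\partial_nD^{-1}$. Hence
\[
G_1^*=-\partial_nD^{-1},\qquad G_2^*=-\mathcal BD^{-3/2},\qquad \mathcal Bv:=\sum_lX_l^*\partial_nv_l. \tag{2.3}
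\]
If $v=0$ on $\Gamma$, then $\partial_nv=-W(v)+(\dv v)n_\Omega$, and so
\[
\mathcal Bv=\dv_\Gamma W(v)+\Lambda_0(\dv v|_\Gamma).
\]
For solenoidal $v$ this is the Neumann datum in (1.5).

For $\lambda=k^2=h^{-2}\ge1$ we set $J=(1+h^2S^2)^{1/4}$ and
\[
T_j(z)=h^{-1}JG_j^*D(D-z)^{-1}G_jJ,\qquad j=1,2. \tag{2.4}
\]
These are bounded operators on $L^2(\Gamma)$, and $T_j(z)^*=T_j(\bar z)$. Since $EJ:L^2(\Gamma)\to\mathcal H$ is an isomorphism, $\nu_j(\lambda)$ is the rank of the spectral projection of $T_j(\lambda)$ for $(-\infty,0)$. For $\im z\ge0$ we have $\im(T_j(z)g,g)_\Gamma\ge0$, whence
\[
\|(T_j(z)-\zeta)^{-1}\|\le|\im\zeta|^{-1}\qquad\text{for }\im\zeta<0. \tag{2.5}
\]

Finally, $E_z=D(D-z)^{-1}E$. Green's formula gives $\Lambda_0-\Lambda_z=zE^*E_z$ and $\sum_lX_l^*E^*EX_l=\Lambda_0$. Using $z(D-z)^{-1}=D(D-z)^{-1}-1$, we obtain on smooth functions
\[
\begin{aligned}
T_1(z)&=\frac1{h^2z}\,J(h\Lambda_0-h\Lambda_z)J,\\
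T_2(z)&=\frac1{(h^2z)^2}\sum_lJ(hX_l)^*(h\Lambda_0-h\Lambda_z)(hX_l)J-\frac1{h^2z}\,Jh\Lambda_0J.
\end{aligned}\tag{2.6}
\]
From now on we omit the index $j$ from $G_j$, $T_j$, $c_j$ and $\nu_j$ in statements that hold for both values.

\section{A priori estimates for the pressure operators}

This section contains the estimates of step (ii) and the proof of Theorem 1.1. We always take
\[
\lambda=k^2\ge1,\qquad h=1/k,\qquad z=\lambda+i\varepsilon k,\qquad0<\varepsilon\le1.
\]
Constants $C$ depend only on $\Omega$, unless a subscript indicates otherwise.

\subsection{Estimates for the Helmholtz equation}

The next two inequalities are proved in Appendix A.

\begin{prop}
(i) For $k\ge1$ and $w\in H^2(\Omega)$,
\[
\|\partial_nw\|_\Gamma\le C\big(\|\nabla_\Gamma w\|_\Gamma+k\|w\|_\Gamma+k\|w\|_\Omega+\|(\Delta+k^2)w\|_\Omega\big). \tag{3.1}
\]
(ii) Let $R\ge1$, $0<\eta<1$ and $0\le\tau\le(1-\eta)R^2$. For $g\in\ran1_{[R,2R]}(S)$ there is $w\in C^\infty(\bar\Omega)$ with $w=g$ and $\partial_nw=(S^2-\tau)^{1/2}g$ on $\Gamma$, such that
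\[
R\|w\|_\Omega+\|(\Delta+\tau)w\|_\Omega\le C_\eta R^{1/2}\|g\|_\Gamma. \tag{3.2}
\]
\end{prop}

We record two consequences. The function $w=(D-z)^{-1}f$ satisfies $\varepsilon k\|w\|_\Omega\le\|f\|_\Omega$ and $\|(\Delta+k^2)w\|_\Omega\le\|f\|_\Omega$. So (3.1) gives $\|\partial_n(D-z)^{-1}f\|_\Gamma\le C\varepsilon^{-1}\|f\|_\Omega$, and the same holds for $\bar z$. By duality, $\|E_zg\|_\Omega\le C\varepsilon^{-1}\|g\|_\Gamma$. Applying (3.1) to $E_zg$, we get
\[
\|h\Lambda_zg\|_\Gamma\le C\varepsilon^{-1}\|J^2g\|_\Gamma. \tag{3.3}
\]
Moreover, $E_z(w|_\Gamma)=w+(D-z)^{-1}(\Delta+z)w$ for $w\in C^\infty(\bar\Omega)$. Therefore
\[
\|\Lambda_z(w|_\Gamma)-\partial_nw\|_\Gamma\le C\varepsilon^{-1}\|(\Delta+z)w\|_\Omega. \tag{3.4}
\]

\subsection{Estimates on spectral clusters}

For integers $m\ge1$, let $\chi_m$ be the spectral projection of $D^{1/2}$ for $(m-1,m]$. The following lemma measures the coupling between a harmonic pressure and such a cluster.

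\begin{lem}
For $\phi\in\ran\chi_m$,
\[
\|G^*\phi\|_\Gamma\le Cm^{-1}\|\phi\|_\Omega,\qquad\|(1-\Pi_{4m})G^*\phi\|_{H^1}\le Cm^{-1/4}\|\phi\|_\Omega. \tag{3.5}
\]
Moreover,
\[
\|JG^*\chi_m\|^2\le Cm^{-2}(1+hm),\qquad\|G^*D^{-1/2}\|_{L^2(\Omega)\to H^{3/2}}\le C. \tag{3.6}
\]
\end{lem}

\begin{proof}
Let $\phi\in\ran\chi_m$ and $\|\phi\|_\Omega=1$. Then $\|(\Delta+m^2)\phi\|_\Omega\le2m$, so that $\|\partial_n\phi\|_\Gamma\le Cm$ by (3.1). Let $R\ge2m$, and take $g$ and $w$ as in Proposition 3.1 (ii) with $\tau=m^2$. By Green's formula and (3.2),
\[
|(\partial_n\phi,g)_\Gamma|=|((\Delta+m^2)\phi,w)_\Omega-(\phi,(\Delta+m^2)w)_\Omega|\le CR^{1/2}\|g\|_\Gamma .
\]
On the other hand, elliptic regularity and the trace theorem give $\|\partial_n\phi\|_{H^{14}}\le Cm^{14+3/2}$. We take the geometric mean of these two bounds with weights $3/4$ and $1/4$:
\[
\|1_{[R,2R]}(S)\partial_n\phi\|_\Gamma\le CR^{3/8}m^{3/8}(m/R)^{7/2}\le Cm^{3/4}(m/R)^3 .
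\]
Summation over $R=2m,4m,8m,\dots$ yields
\[
\|(1-\Pi_{2m})\partial_n\phi\|_{H^s}\le Cm^{s+3/4},\qquad s=1,2. \tag{3.7}
\]
The operator $D^{-1/2}$ maps $\ran\chi_m$ into itself with norm at most $C/m$. So (3.5) for $G_1$ follows from (2.3).

For $G_2$, we split $f=\partial_nD^{-3/2}\phi$ into $f'=\Pi_{2m}f$ and $f''=f-f'$. By what was just proved,
\[
\|f'\|_{H^1}+\|f''\|_{H^1}\le Cm^{-1},\qquad\|f''\|_{H^2}\le Cm^{-1/4}.
\]
We have $G_2^*\phi=-\sum_lX_l^*f_l$, and $X_l^*$ has order one. This proves the first bound in (3.5) and handles the contribution of $f''$ to the second. For $f'$, take $\psi\in C_c^\infty(-4,4)$ with $\psi=1$ on $[-2,2]$. Then
\[
(1-\Pi_{4m})X_l^*f_l'=(1-\Pi_{4m})[X_l^*,\psi(S/m)]f_l'.
\]
The operators $\psi(S/m)$, $m\ge1$, form a bounded family of pseudodifferential operators of order zero and type $(1,0)$ \cite[Chapter XII]{Ta}. Hence the commutators are uniformly bounded on $H^1$, and (3.5) follows.

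From (3.5) we get $\|G^*\phi\|_{H^1}\le C$. Together with $\|Jf\|_\Gamma^2\le\|f\|_\Gamma(\|f\|_\Gamma+h\|f\|_{H^1})$, this gives the first bound in (3.6). The second follows from (2.3), because $\partial_nD^{-3/2}$ and $\partial_nD^{-2}$ map $L^2(\Omega)$ into $H^{3/2}$ and $H^{5/2}$.
\end{proof}

\subsection{Passage to complex parameters}

For $0<\delta\le1$, let $r_\delta(k)$ be $n$ times the number of eigenvalues of the scalar operator $D^{1/2}$ in $[k-\delta,k+\delta]$. By (1.2), $r_\delta(k)\le Ck^{n-1}$.

\begin{lem}
(i) Let $\lambda$ be regular and $\varepsilon=\delta^3$. Then
\[
T(\lambda)-T(z)=Y'+Y'',\qquad\rank Y'\le r_\delta(k),\qquad\|Y''\|\le C\delta. \tag{3.8}
\]
(ii) Let $M\ge12$ and $\Pi=\Pi_{Mk}$. Then
\[
\|(1-\Pi)(T(z)-c)\|+\|(T(z)-c)(1-\Pi)\|\le C\varepsilon^{-1}M^{-1/2}. \tag{3.9}
\]
(iii) We have $\|T(z)\|\le C_\varepsilon$ for all $k\ge1$.
\end{lem}

\begin{proof}
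(i) By (2.4), $T(\lambda)-T(z)=h^{-1}JG^*\Phi(D^{1/2})GJ$, where
\[
\Phi(r)=\frac{r^2(\lambda-z)}{(r^2-\lambda)(r^2-z)},\qquad|\Phi(r)|\le\frac{\varepsilon k\,r^2}{(r+k)^2(r-k)^2}.
\]
Let $Y'$ be the contribution of $|r-k|\le\delta$. We decompose the rest into clusters and use (3.6) to get
\[
\|Y''\|\le Ck\sum_{m\ge1}\frac{\varepsilon k\,m^2}{(m+k)^2\delta^2(1+|m-k|)^2}\cdot\frac{1+hm}{m^2}\le\frac{C\varepsilon}{\delta^2}=C\delta.
\]

(ii) We estimate the first norm. The second is the same expression with $\bar z$ in place of $z$, and the proof does not change. Note that
\[
\|(1-\Pi)J\|_{H^s\to L^2}\le Ch^sM^{1/2-s},\qquad s=1,\ 3/2. \tag{3.10}
\]
Let $m_0=\lceil2k\rceil\le3k$ and $\chi=\sum_{m>m_0}\chi_m$. We write $T(z)-c=I+II+III$ with
\begin{align*}
I&=h^{-1}JG^*GJ-c,\\
II&=h^{-1}z\sum_{m\le m_0}JG^*\chi_m(D-z)^{-1}\chi_mGJ,\\
III&=h^{-1}z\,JG^*D^{-1/2}\cdot D(D-z)^{-1}\chi\cdot D^{-1/2}\chi GJ.
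\end{align*}

On $\ran(1-\Pi)$, the operator $h^{-1}J^2(1+S^2)^{-1/2}-1$ has norm at most $M^{-2}$. The operator in (2.2) maps $H^{-1/2}$ to $H^{3/2}$, and $\|J\|_{L^2\to H^{-1/2}}\le1$. So (3.10) gives
\[
\|(1-\Pi)I\|\le M^{-2}+Ch^{1/2}M^{-1}.
\]

For $m\le m_0$ we have $4m\le Mk$. Hence (3.5), (3.6) and (3.10) give
\[
\|(1-\Pi)JG^*\chi_m\|\le ChM^{-1/2}m^{-1/4},\qquad\|\chi_mGJ\|\le Cm^{-1}.
\]
Also $\|(D-z)^{-1}\chi_m\|\le C/(\varepsilon k(1+|m-k|))$. Thus
\[
\|(1-\Pi)II\|\le\frac{Ck}{\varepsilon M^{1/2}}\sum_{m\le3k}\frac{m^{-5/4}}{1+|m-k|}\le\frac{C}{\varepsilon M^{1/2}}\big(1+k^{-1/4}\log2k\big).
\]

In $III$ the middle factor has norm at most $4/3$. By (3.6), the squared norm of the last factor is at most $C\sum_{m>2k}hm^{-3}\le Ch^3$. By (3.6) and (3.10), $\|(1-\Pi)JG^*D^{-1/2}\|\le Ch^{3/2}M^{-1}$. Hence $\|(1-\Pi)III\|\le CM^{-1}$, and (3.9) is proved.

(iii) Take $M=12$. The operators $J^3\Pi$ and $J^2hX_lJ\Pi$ are bounded on $L^2(\Gamma)$ uniformly in $k$. By (2.6) and (3.3), $\|\Pi T(z)\Pi\|\le C_\varepsilon$. The remaining blocks are bounded by (3.9).
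\end{proof}

\begin{proof}[Proof of Theorem 1.1]
We fix $\delta$ so small that $\|Y''\|\le c/4$ in (3.8), and then $M$ so large that the right-hand side of (3.9) is at most $c/4$. Then
\[
(T(\lambda)g,g)_\Gamma\ge\tfrac c2\|g\|_\Gamma^2\qquad\text{for }g\in\ker\Pi\cap\ker Y'.
\]
Using Weyl's law on the closed manifold $\Gamma$, we conclude that
\[
\nu(\lambda)\le\rank\Pi+r_\delta(k)\le Ck^{n-1}. \tag{3.11}
\]
The assertion follows from (1.2) and (1.8).
\end{proof}

\section{Localization in phase space}

It remains to find the asymptotics of $\nu_1$ and $\nu_2$. We first compute the action of $T(z)$ on functions concentrated at one point of $T^*\Gamma$, and then integrate over these points. In the first two subsections, $\varepsilon$ is fixed and $k\to\infty$.

\subsection{Wave packets}

By a \textit{family} we mean a bounded map $k\mapsto g$ from $[1,\infty)$ to $L^2(\Gamma)$. We write $o(1)$ for a family that tends to zero in $L^2(\Gamma)$. For families of smooth functions, we write $g\simeq g'$ if $J^s(g-g')=o(1)$ for every $s$.

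Let $\rho=(x_0,\xi)\in T^*\Gamma$ with $\xi\ne0$. A family $g$ is a \textit{packet at} $\rho$ if, in local coordinates,
\[
g\simeq h^{-(n-1)/4}\theta(x)\,e^{i\xi\cdot(x-x_0)/h}\,a\big(h^{-1/2}(x-x_0)\big). \tag{4.1}
\]
Here $a$ is a Schwartz function independent of $h$, and $\theta$ is a cut-off function equal to one near $x_0$.

More generally, let $\varphi$ be real and smooth with $\varphi(x_0)=0$ and $d\varphi(x_0)=\xi$. Let $\psi$ be a diffeomorphism from a neighborhood of $\supp\theta$ into $\R^{n-1}$ with $\psi(x_0)=0$. Let $A(x,\cdot)$ be a Schwartz function depending smoothly on $x$. Then
\[
h^{-(n-1)/4}\theta(x)\,e^{i\varphi(x)/h}A\big(x,h^{-1/2}\psi(x)\big) \tag{4.2}
\]
is a packet at $\rho$, with $a(Y)=e^{i\varphi''(x_0)Y\cdot Y/2}A(x_0,\psi'(x_0)Y)$. Indeed, the substitution $x=x_0+h^{1/2}Y$ and dominated convergence show that the difference is $o(1)$. Both families stay bounded after $J^s$ is applied, so interpolation gives $\simeq$. In particular, the notion of a packet does not depend on the coordinates.

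We use three standard properties of a packet $g$ at $\rho$.
\begin{itemize}
\item[(a)] If $Q$ is a classical pseudodifferential operator of order $l$ with principal symbol $Q_0$, then $h^lQg\simeq Q_0(\rho)g$.
\item[(b)] If $\Phi$ is a polynomially bounded Borel function that is continuous at $|\xi|$, then $\Phi(hS)g\simeq\Phi(|\xi|)g$.
\item[(c)] If $g'$ is a packet at $\rho'$, then $(g,g')_\Gamma$ converges. The limit is zero when $\rho'\ne\rho$.
\end{itemize}
Properties (a) and (c) hold because (4.1) concentrates at $x_0$ and its Fourier transform concentrates within $O(h^{-1/2})$ of $\xi/h$. Property (b) follows from (a) for $Q=S^2$ and the spectral theorem.

We put
\[
\sigma(\rho)=\sqrt{1-|\xi|^2}\ \ \text{ for }|\xi|<1,\qquad
\mu(\rho)=\begin{cases}-i\sigma(\rho),&|\xi|<1,\\ \sqrt{|\xi|^2-1},&|\xi|>1.\end{cases}
\]
For $|\xi|<1$, we follow the ray from $x_0$ in the inward unit direction $e=\xi-\sigma(\rho)n_\Omega(x_0)$ until it first meets $\Gamma$, at the point $x_1=x_0+\ell(\rho)e$. If it does so transversally, we set $\beta(\rho)=(x_1,\xi_1)$, where $\xi_1$ is the tangential part of $e$ at $x_1$. This is the billiard map. It preserves the symplectic volume $d\rho$, and all its iterates are defined almost everywhere in $\{|\xi|<1\}$. The billiard flow is the suspension of $\beta$. So $\Omega$ is non-periodic exactly when the periodic points of $\beta$ form a null set.

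\begin{prop}
Let $g$ be a packet at $\rho=(x_0,\xi)$.

\noindent(i) If $|\xi|>1$, then $h\Lambda_zg=\mu(\rho)g+o(1)$.

\noindent(ii) Let $|\xi|<1$, and let $\rho'=\beta(\rho)$ be defined, with non-zero covector. Write $\ell=\ell(\rho)$. Then there is a packet $g'$ at $\rho'$ such that
\begin{gather*}
h\Lambda_z(g+e^{ik\ell}g')=\mu(\rho)g-\mu(\rho')e^{ik\ell}g'+o(1), \tag{4.3}\\
\sigma(\rho')\lim\|g'\|_\Gamma^2=e^{-\varepsilon\ell}\sigma(\rho)\lim\|g\|_\Gamma^2. \tag{4.4}
\end{gather*}
\end{prop}

\begin{proof}
By (3.3), $f\simeq0$ implies $h\Lambda_zf=o(1)$. We use this in both parts.

(i) Choose $b>1$ with $b<|\xi|<2b$, and let $R=bk$. By (b), we may replace $g$ by $1_{[R,2R]}(S)g$. Proposition 3.1 (ii) with $\tau=k^2$ gives an extension $w$ with $\|(\Delta+z)w\|_\Omega=O(k^{1/2})$. By (3.4), $h\Lambda_zg=(h^2S^2-1)^{1/2}g+o(1)$. The assertion follows from (b).

(ii) We use the coordinates $x=x_0+se+y$ in $\R^n$, where $y\perp e$. Let $U(s,Y)$ solve $2i\partial_sU+\Delta_YU=0$ with a Schwartz initial value $U(0,\cdot)$ to be chosen. Put $A=e^{-\varepsilon s/2}U$ and
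\[
w_0=h^{-(n-1)/4}e^{iks}A(s,h^{-1/2}y).
\]
Since $2i\partial_sA+\Delta_YA+i\varepsilon A=0$, we have
\[
(\Delta+z)w_0=h^{-(n-1)/4}e^{iks}(\partial_s^2A)(s,h^{-1/2}y).
\]
Let $w=\theta_0w_0$, where $\theta_0\in C_c^\infty(\R^n)$ equals one near the segment $[x_0,x_1]$. By transversality, we can choose $\supp\theta_0$ so that it meets $\Gamma$ only in small neighborhoods of $x_0$ and $x_1$, and meets $\bar\Omega\cap\{y=0\}$ only in the segment. Then the terms containing derivatives of $\theta_0$ are $O(h^N)$ in $\Omega$ for every $N$. So $\|(\Delta+z)w\|_\Omega=O(1)$, and (3.4) yields
\[
h\Lambda_z(w|_\Gamma)=h\partial_nw+o(1)=i(e\cdot n_\Omega)w|_\Gamma+o(1).
\]

Near $x_0$, the trace $w|_\Gamma$ has the form (4.2) with $\varphi=s$ and $\psi=y$. The Jacobian of $\psi$ at $x_0$ with respect to surface measure has modulus $\sigma(\rho)>0$. We can therefore choose $U(0,\cdot)$ so that this part of the trace is $\simeq g$. Near $x_1$, the trace is $e^{ik\ell}g'$, where $g'$ has the form (4.2) with $\varphi=s-\ell$ and $\psi=y$. Thus $g'$ is a packet at $\rho'$.

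Since $e\cdot n_\Omega$ equals $-\sigma(\rho)$ at $x_0$ and $\sigma(\rho')$ at $x_1$, we obtain (4.3). Finally,
\[
\sigma(\rho)\|g\|_\Gamma^2\to\|U(0,\cdot)\|_{L^2}^2,\qquad\sigma(\rho')\|g'\|_\Gamma^2\to e^{-\varepsilon\ell}\|U(\ell,\cdot)\|_{L^2}^2 .
\]
The $L^2$-norm of $U$ is conserved, and (4.4) follows.
\end{proof}

\subsection{Propagation along a trajectory}

For $|\xi|<1$ we write $\rho_m=\beta^m(\rho)$, $L_0=0$ and $L_m=\ell(\rho_0)+\dots+\ell(\rho_{m-1})$. We call $\rho$ \textit{good} if all $\rho_m$ are defined and have non-zero covectors, $L_m\to\infty$, and $\limsup_m\sigma(\rho_m)>0$. Poincar\'e's recurrence theorem, applied to the sets $\{\sigma>1/p,\ \ell>1/p\}$ for $p=1,2,\dots$, shows that almost every $\rho$ with $|\xi|<1$ is good.

For a good $\rho$, let $\F_m$ consist of the families $e^{ikL_m}g$, where $g$ is a packet at $\rho_m$. Let $\F_{>m}$ be the closure of the linear span of $\bigcup_{p>m}\F_p$ with respect to the seminorm $\limsup_{k\to\infty}\|\cdot\|_\Gamma$. This is a closed subspace of the Banach space of all families with the supremum norm. We also call every $\rho$ with $|\xi|>1$ good. In that case only $m=0$ occurs, and $\F_{>0}$ denotes the space of families that are $o(1)$.

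Replacing $h\Lambda_z$ by $\mu$ in (2.6) and using $\mu^2=|\xi|^2-1$, we are led to the symbols
\[
\begin{aligned}
t_1(\rho)&=(1+|\xi|^2)^{1/2}(|\xi|-\mu),\\
t_2(\rho)&=(1+|\xi|^2)^{1/2}\big(2|\xi|^2(|\xi|-\mu)-|\xi|\big)=(1+|\xi|^2)^{1/2}|\xi|(|\xi|-\mu)^2 .
\end{aligned}
\]
For $|\xi|<1$ we have $|\xi|-\mu=e^{i\arccos|\xi|}$. Therefore
\[
\arg t_j=j\arccos|\xi|\in(0,\pi)\ \text{ for }0<|\xi|<1,\qquad t_j>0\ \text{ for }|\xi|>1. \tag{4.5}
\]

\begin{lem}
Let $g$ be a packet at a good point $\rho$, and let $\im\zeta<0$. Then
\[
(T(z)-\zeta)^{-1}g-(t(\rho)-\zeta)^{-1}g\in\F_{>0}. \tag{4.6}
\]
\end{lem}

\begin{proof}
We first show that
\[
(h\Lambda_z-\mu(\rho_m))\F_m\subset\F_{>m}. \tag{4.7}
\]
For $|\xi|>1$ this is Proposition 4.1 (i). Let $|\xi|<1$ and $g_m\in\F_m$. Repeated use of (4.3) produces $g_p\in\F_p$ for $p>m$ such that, for each $N>m$,
\[
(h\Lambda_z-\mu(\rho_m))g_m-(-1)^{N-m}h\Lambda_zg_N
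\]
is a linear combination of $g_{m+1},\dots,g_N$ up to $o(1)$. By (3.3), (b) and (4.4),
\[
\limsup_{k\to\infty}\|h\Lambda_zg_N\|_\Gamma^2\le C\varepsilon^{-2}\sigma(\rho_N)^{-1}e^{-\varepsilon(L_N-L_m)}\lim_{k\to\infty}\|g_m\|_\Gamma^2 .
\]
Since $\rho$ is good, the right-hand side tends to zero along a sequence of $N$. This proves (4.7).

Next let $M>\max\{12,|\xi|\}$ and $\Pi=\Pi_{Mk}$. The operators $\Pi J$ and $\Pi J(hX_l)^*$ are uniformly bounded. By (a) and (b), they act on each $\F_p$ as scalars up to $o(1)$. Hence they preserve $\F_{>m}$. From (2.6), (4.7), (a), (b) and $h^2z\to1$, we conclude that
\[
\Pi T(z)g_m-t(\rho_m)g_m\in\F_{>m}\qquad\text{for }g_m\in\F_m .
\]
Moreover, $(1-\Pi)T(z)g_m=(1-\Pi)(T(z)-c)g_m+o(1)$. Letting $M\to\infty$ and using (3.9), we obtain $(T(z)-t(\rho_m))\F_m\subset\F_{>m}$.

By Lemma 3.3 (iii), $T(z)$ is uniformly bounded, so it preserves $\F_{>0}$. It follows that $T(z)^pg-t(\rho)^pg\in\F_{>0}$ for all $p\ge0$. The Neumann series now gives (4.6) for large $|\zeta|$. By (2.5), the left-hand side of (4.6) is a holomorphic function of $\zeta$ in the lower half-plane, with values in the Banach space of families. Its class modulo $\F_{>0}$ vanishes for large $|\zeta|$, and hence identically.
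\end{proof}

\subsection{Counting negative eigenvalues}

We prove Theorems 1.2 and 1.3 together. For a bounded measurable function $F(k)$ and $K>1$, we set
\begin{align*}
&\textit{Case }\text{(I), $\Omega$ non-periodic:}&[F]_K&=F(K),\\
&\textit{Case }\text{(II), $\Omega$ arbitrary:}&[F]_K&=\frac1{K-1}\int_1^KF(k)\,dk.
\end{align*}
In Case (I), $K^2$ is restricted to regular values. The two cases enter only through the following two facts.

The first is
\[
\limsup_{K\to\infty}\,[h^{n-1}r_\delta]_K\le C\delta. \tag{4.8}
\]
In Case (I) this follows from (1.3). In Case (II), an eigenvalue $r$ of $D^{1/2}$ contributes at most $C\delta(1+r)^{1-n}$ to $\int_1^Kh^{n-1}r_\delta\,dk$. By (1.2), the sum over $r\le K+1$ is at most $C\delta K$.

The second concerns a packet $g$ at $\rho$ and $f\in\F_{>0}$, both measurable in $k$. For almost every $\rho$,
\[
\big[(f,g)_\Gamma\big]_K\to0\qquad\text{as }K\to\infty. \tag{4.9}
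\]
It is enough to check this for $f=e^{ikL_m}g'$, where $g'$ is a packet at $\rho_m$ and $m\ge1$. By (c), $(f,g)_\Gamma-\alpha e^{ikL_m}\to0$ for some constant $\alpha$. In Case (I), almost every $\rho$ satisfies $\rho_m\ne\rho$ for all $m\ge1$, and then $\alpha=0$. In Case (II), the mean of $e^{ikL_m}$ tends to zero because $L_m>0$.

\begin{lem}
In both cases, for $j=1,2$,
\[
\lim_{K\to\infty}\big[h^{n-1}\nu_j(k^2)\big]_K=\frac{j\kappa_n}{4}\,a_{n-1}|\Gamma|. \tag{4.10}
\]
\end{lem}

\begin{proof}
Fix $M\ge12$, and let $\Pi=\Pi_{Mk}$ and $B_M=\{\rho\in T^*\Gamma\mid|\xi|<M\}$. By Weyl's law on $\Gamma$,
\[
(2\pi h)^{n-1}\rank\Pi\to|B_M|. \tag{4.11}
\]

\textit{Step 1. Traces in terms of packets.} Take finitely many real cut-off functions with $\sum_\alpha\theta_\alpha^2=1$ on $\Gamma$. We choose each of them supported in a chart in which the surface measure is the Lebesgue measure. For $\rho=(x,\xi)\in\R^{2n-2}$ put
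\[
g_{\alpha,\rho}(y)=(\pi h)^{-(n-1)/4}\theta_\alpha(y)\exp\Big(\frac{i\xi\cdot(y-x)}h-\frac{|y-x|^2}{2h}\Big).
\]
Plancherel's theorem gives $\sum_\alpha\int|(f,g_{\alpha,\rho})_\Gamma|^2d\rho=(2\pi h)^{n-1}\|f\|_\Gamma^2$. Hence, for every bounded operator $Q$,
\[
(2\pi h)^{n-1}\Tr(\Pi Q\Pi)=\sum_\alpha\int(Q\Pi g_{\alpha,\rho},\Pi g_{\alpha,\rho})_\Gamma\,d\rho .
\]
Let $B_{M,\alpha}$ be the part of $B_M$ over $\supp\theta_\alpha$. For almost every $\rho\in B_{M,\alpha}$, the family $g_{\alpha,\rho}$ is a packet at $\rho$. It has norm at most one and satisfies $\Pi g_{\alpha,\rho}\simeq g_{\alpha,\rho}$ and $\|g_{\alpha,\rho}\|_\Gamma^2\to\theta_\alpha(x)^2$. Taking $Q=1$ and comparing with (4.11), we see that the integrals of $\|\Pi g_{\alpha,\rho}\|_\Gamma^2$ over the complements of $B_{M,\alpha}$ tend to zero. Consequently,
\[
(2\pi h)^{n-1}\Tr(\Pi Q\Pi)-\sum_\alpha\int_{B_{M,\alpha}}(Qg_{\alpha,\rho},g_{\alpha,\rho})_\Gamma\,d\rho\to0
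\]
whenever $Q=Q(k)$ is uniformly bounded.

We apply this to $Q=(T(z)-\zeta)^{-1}$ with $\im\zeta<0$. By (2.5), (4.6), (4.9) and dominated convergence,
\[
\big[(2\pi h)^{n-1}\Tr\big(\Pi(T(z)-\zeta)^{-1}\Pi\big)\big]_K\to\int_{B_M}\frac{d\rho}{t(\rho)-\zeta}. \tag{4.12}
\]
The limit does not depend on $\varepsilon$.

\textit{Step 2. Return to the real axis.} Let $\varepsilon=\delta^3$. By (3.8),
\[
(T(z)-\zeta)^{-1}-(T(\lambda)-\zeta)^{-1}=(T(z)-\zeta)^{-1}(Y'+Y'')(T(\lambda)-\zeta)^{-1}.
\]
By (2.5), the left-hand side has norm at most $C_\zeta$, and the term with $Y''$ has norm at most $C_\zeta\delta$. So the term with $Y'$ has norm at most $C_\zeta$ and rank at most $r_\delta$. Replacing $z$ by $\lambda$ therefore changes the trace in (4.12) by at most $C_\zeta(r_\delta+\delta\rank\Pi)$. In view of (4.8) and (4.11), we may let $\delta\to0$. It follows that (4.12) also holds with $T(\lambda)$ in place of $T(z)$.

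We define positive measures on $\R$ by
\[
\mathfrak m_k(A)=(2\pi h)^{n-1}\Tr\big(\Pi\,1_A(T(\lambda))\,\Pi\big),\qquad\mathfrak m=\int_{B_M}\mathfrak p_{t(\rho)}\,d\rho .
\]
Here $\mathfrak p_t$ is the harmonic measure of the upper half-plane with pole $t$, understood as the Dirac mass if $t$ is real. Its Stieltjes transform at $\zeta$ is $(t-\zeta)^{-1}$.

We have shown that the Stieltjes transforms of $[\mathfrak m_k]_K$ converge to that of $\mathfrak m$. The total masses converge by (4.11). Hence $[\mathfrak m_k]_K\to\mathfrak m$ weakly. By (4.5), $\mathfrak m$ has no atom at zero. Let $P$ be the spectral projection of $T_j(\lambda)$ for $(-\infty,0)$. Since $\mathfrak p_t((-\infty,0))=\pi^{-1}\arg t$, we obtain
\[
\big[h^{n-1}\Tr(\Pi P\Pi)\big]_K\to\frac{j|\Gamma|}{\pi(2\pi)^{n-1}}\int_{|\xi|<1}\arccos|\xi|\,d\xi=\frac{j\kappa_n}{4}a_{n-1}|\Gamma|. \tag{4.13}
\]
The last equality holds because $\{\arccos|\xi|>\varphi\}$ is a ball of radius $\cos\varphi$ in $\R^{n-1}$.

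\textit{Step 3. High frequencies.} With the Hilbert--Schmidt norm $\|\cdot\|_{HS}$, we have
\[
\nu(\lambda)=\Tr P=\Tr(\Pi P\Pi)+\|(1-\Pi)P\|_{HS}^2 .
\]
By the spectral theorem, $P=(T(\lambda)-c)Q$ for an operator $Q$ with $\|Q\|\le1/c$. So (3.8) and (3.9) show that $(1-\Pi)P$ is the sum of an operator of rank at most $r_\delta$ and an operator of norm at most $C(\delta+\delta^{-3}M^{-1/2})$. It is also a contraction of rank at most $Ck^{n-1}$, by (3.11). Summing the squares of its singular values, we get
\[
h^{n-1}\|(1-\Pi)P\|_{HS}^2\le h^{n-1}r_\delta+C(\delta+\delta^{-3}M^{-1/2})^2 .
\]
We apply $[\,\cdot\,]_K$ and let first $K\to\infty$, then $M\to\infty$, and finally $\delta\to0$. By (4.8) and (4.13), this yields (4.10).
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
By Case (I) of Lemma 4.3,
\[
\nu_j(\lambda)=\tfrac14j\kappa_na_{n-1}|\Gamma|\lambda^{(n-1)/2}+o(\lambda^{(n-1)/2})
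\]
for regular $\lambda$. Inserting this and (1.3) into (1.8), we obtain (1.6) and (1.7).
\end{proof}

\begin{proof}[Proof of Theorem 1.3]
We write $\int_1^\lambda\nu_j(s)\,ds=\int_1^{\sqrt\lambda}2k^n\cdot k^{1-n}\nu_j(k^2)\,dk$ and integrate by parts. Case (II) of Lemma 4.3 gives
\[
\int_1^\lambda\nu_j(s)\,ds=\frac{j\kappa_n}{2(n+1)}a_{n-1}|\Gamma|\lambda^{(n+1)/2}+o(\lambda^{(n+1)/2}).
\]
The assertion follows from (1.8) and the integrated form of (1.3), which holds for all smooth domains \cite{FG}.
\end{proof}

\appendix
\section{Two estimates near the boundary}

For completeness we prove Proposition 3.1. The first part is Rellich's inequality, and the second is a boundary layer construction.

\begin{proof}[Proof of Proposition 3.1]
(i) Put $f=(\Delta+k^2)w$, and let $Z$ be a smooth real vector field on $\bar\Omega$ with $Z=n_\Omega$ on $\Gamma$. Integration by parts gives
\begin{multline*}
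\int_\Gamma\big(|\partial_nw|^2-|\nabla_\Gamma w|^2+k^2|w|^2\big)=2\re\int_\Omega f\,Z\cdot\nabla\bar w\\
+\int_\Omega\Big(2\re\sum_{l,p}\partial_lZ_p\,\partial_lw\,\partial_p\bar w-(\dv Z)\big(|\nabla w|^2-k^2|w|^2\big)\Big).
\end{multline*}
Hence
\[
\|\partial_nw\|_\Gamma^2\le\|\nabla_\Gamma w\|_\Gamma^2+C\big(\|f\|_\Omega^2+\|\nabla w\|_\Omega^2+k^2\|w\|_\Omega^2\big).
\]
Green's formula gives
\[
\|\nabla w\|_\Omega^2\le k^2\|w\|_\Omega^2+\|f\|_\Omega\|w\|_\Omega+\|\partial_nw\|_\Gamma\|w\|_\Gamma .
\]
We absorb the last term by Young's inequality and obtain (3.1).

(ii) Let $d$ be the distance to $\Gamma$. In a collar $\Gamma\times[0,d_0)$ we have
\[
\Delta=\partial_d^2-S^2+b\,\partial_d+d\,Q_d,
\]
where $b$ is smooth and $Q_d$ is a smooth family of second order differential operators on $\Gamma$. Take $\theta\in C_c^\infty([0,d_0))$ equal to one near zero, and set
\[
w=\theta(d)\exp\big(-d(S^2-\tau)^{1/2}\big)g .
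\]
This function has the stated boundary values. On $\ran1_{[R,2R]}(S)$, the operator $(S^2-\tau)^{1/2}$ lies between $\eta^{1/2}R$ and $2R$, and $\partial_d^2-S^2+\tau$ annihilates the exponential. Thus, for each $d$,
\[
R\|w(\cdot,d)\|_\Gamma+\|(\Delta+\tau)w(\cdot,d)\|_\Gamma\le C(R+dR^2)e^{-\eta^{1/2}Rd}\|g\|_\Gamma .
\]
Squaring and integrating in $d$ gives (3.2).
\end{proof}

\end{document}
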